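\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\ve{\varepsilon}
\def\diag{\operatorname{diag}}
\def\adj{\operatorname{adj}}
\def\tr{\operatorname{tr}}
\def\Res{\operatorname{Res}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newcommand{\rf}[1]{(\ref{#1})}

\begin{document}
\begin{center}
{\bf\large Horn density for real symmetric matrices

\smallskip
and the theta series of the lattice $D_4$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
For every $n$ we compute the law of the spectrum of a sum of two real symmetric $n\times n$ matrices with given simple spectra and random eigenbases, and the kernel of the product formula for zonal spherical functions on $GL(n,\R)$. Both are integrals, over plane hyperbolic curves, of an explicit function built from the Siegel theta series of the lattice $D_4$.
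\end{abstract}

\section{Introduction}

{\bf 1.} Let $a=(a_1,\ldots,a_n)$ and $b=(b_1,\ldots,b_n)$ be real tuples, each with distinct entries. Put
\begin{equation}\label{i1}
A=\diag(a),\qquad B=k\diag(b)k^T,
\end{equation}
where $k$ is distributed by the normalized Haar measure on $O(n)$. The real probabilistic Horn problem \cite{Z,CZ} asks for the joint density of the eigenvalues of $A+B$.

For positive $a,b$ one may ask the same about $AB$. This is the problem of finding the kernel of the product formula
\begin{equation}\label{i2}
\varphi(a)\varphi(b)=\int_{O(n)}\varphi\big(\operatorname{spec}AB\big)\,dk .
\end{equation}
Here $\varphi$ is a zonal spherical function of $GL(n,\R)/O(n)$, written as a function of the squared singular values. Up to a gauge factor, $\varphi$ is a wave function of the hyperbolic Sutherland model with coupling constant $1/2$, see \cite{OP}.

{\bf 2.} For complex groups the spherical functions are elementary, and both problems are solved in every rank \cite{DRW,GS1,Z}. Much less is known in the real case. The kernel for $n=2$ is classical \cite{FK}. R.~Coquereaux and J.-B.~Zuber \cite{CZ} expressed the Horn density for $n=3$ by a single integral. The degenerate case of a summand of rank one is solved for all $n$, see \cite{FZ}. In general rank there are qualitative results: the existence of the kernel in \rf{i2} is due to P.~Graczyk and P.~Sawyer \cite{GS2}, and the possible singular loci of the Horn density are found in \cite{CMZ}. To our knowledge, no formula for simple spectra and general $n$ has been available. The aim of this paper is to give one.

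We use the plane curve
\begin{equation}\label{i3}
f(x,y)=\det(1+xA+yB)=\sum_{i+j\le n}f_{ij}x^iy^j=0 .
\end{equation}
Such curves were characterized by J.~W.~Helton and V.~Vinnikov \cite{V,HV}. D.~Speyer \cite{S} applied them to the classical Horn problem, that is, to the support of the density.

{\bf 3.} Throughout the paper $n\ge3$, $e_i$ are the elementary symmetric functions, and
\begin{equation*}
N=\binom n2,\qquad g=\binom{n-1}2,\qquad
\Delta(a)=\prod_{i<j}|a_i-a_j|,\qquad
\kappa_n=\prod_{m=1}^n\frac{\pi^{m/2}}{\Gamma(m/2)} .
\end{equation*}
We identify a polynomial $f(x,y)$ of degree at most $n$ with the form $F(x_0,x_1,x_2)$ of degree $n$ such that $f(x,y)=F(1,x,y)$. Its discriminant is \cite[Ch.~13]{GKZ}
\begin{equation}\label{i4}
D(f)=n^{-(n^2-3n+3)}\Res(\partial_0F,\partial_1F,\partial_2F).
\end{equation}
If $D(f)\ne0$, then $\Sigma=\{F=0\}\subset\PP^2$ is a smooth curve of genus $g$, with the basis of holomorphic differentials
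\begin{equation}\label{i5}
\frac{x^iy^j\,dx}{\partial_yf},\qquad i,j\ge0,\quad i+j\le n-3 .
\end{equation}
Given a symplectic basis $\alpha_1,\ldots,\alpha_g,\beta_1,\ldots,\beta_g$ of $H_1(\Sigma,\Z)$, denote by $2\pi\imath\,\Omega$ the matrix of $\alpha$-periods of \rf{i5}, and by $\tau$ the Riemann matrix.

A real polynomial $f$ with $f(0,0)=1$ is {\it strictly hyperbolic} if $t\mapsto F(t,x,y)$ has $n$ distinct real roots for every real $(x,y)\ne0$. Let $\cH$ be the set of such polynomials with $D(f)\neq0$. For $f\in\cH$ complex conjugation acts on $H_1(\Sigma,\Z)$ and changes the sign of the intersection form. So the anti-invariant classes form a primitive Lagrangian sublattice $\Lambda^-$. We call a symplectic basis {\it adapted} if $\alpha_1,\ldots,\alpha_g$ span $\Lambda^-$.

Let $D_4\subset\Z^4$ be the lattice of vectors with even sum of coordinates, and
\begin{equation*}
\Theta_{D_4}(\tau)=\sum_{v_1,\ldots,v_g\in D_4}\exp\Big(\pi\imath\sum_{j,l=1}^g\tau_{jl}\,(v_j,v_l)\Big).
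\end{equation*}
Using an adapted basis, set
\begin{equation}\label{i6}
W(f)=\frac{\Theta_{D_4}(\tau)}{(\det\Omega)^2\,|D(f)|^{1/2}},\qquad f\in\cH,
\end{equation}
and put $W(f)=0$ for $f\notin\cH$. Another adapted basis gives $\pm\det\Omega$ and $U\tau U^T+S$ with $U\in GL(g,\Z)$ and $S$ integral symmetric. Since $D_4$ is even, $W$ does not depend on this choice. We shall see that $W>0$ on $\cH$.

\begin{theorem}\label{t1}
For the matrices \rf{i1}, the $N$ mixed coefficients $f_{ij}$, $i,j\ge1$, of the polynomial \rf{i3} have the joint density
\begin{equation}\label{i7}
\kappa_n^{-1}\,W(f)
\end{equation}
with respect to Lebesgue measure on $\R^N$. Here $f_{i0}=e_i(a)$ and $f_{0j}=e_j(b)$.
\end{theorem}
This answers both questions.

\begin{theorem}\label{t2}
{\rm(i)} The eigenvalues $c_1>\ldots>c_n$ of $A+B$ are distributed on the hyperplane $\sum c_i=\sum a_i+\sum b_i$ by the law
\begin{equation}\label{i8}
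\frac{\Delta(c)}{\kappa_n}\Bigg(\int_{\R^g}W(f)\prod_{\substack{i\ge2,\ j\ge1\\ i+j\le n}}df_{ij}\Bigg)dc_1\cdots dc_{n-1}.
\end{equation}
The remaining coefficients of $f$ are fixed by the conditions
\begin{equation*}
f(t,0)=\prod_i(1+a_it),\quad f(0,t)=\prod_i(1+b_it),\quad f(t,t)=\prod_i(1+c_it).
\end{equation*}
{\rm(ii)} Let all $a_i,b_i$ be positive. Every zonal spherical function satisfies the relation
\begin{equation}\label{i9}
\varphi(a)\varphi(b)=\int\varphi(c)\,\frac{\Delta(c)}{\kappa_n\,e_n(a)^{n-1}}
\Bigg(\int_{\R^g}W(f)\prod_{\substack{i,j\ge1\\ i+j<n}}df_{ij}\Bigg)\prod_{i=1}^{n-1}\frac{dc_i}{c_i}.
\end{equation}
The outer integral is over $c_1>\ldots>c_n>0$ with $e_n(c)=e_n(a)e_n(b)$, and
\begin{equation*}
f(t,0)=\prod_i\Big(1+\frac t{a_i}\Big),\quad f(0,t)=\prod_i(1+b_it),\quad
F(0,x,y)=\prod_i\frac{x+c_iy}{a_i}.
\end{equation*}
\end{theorem}
The inner integrals have dimension $g$, as do the hive polytopes whose volumes solve the Hermitian problem \cite{CMZ}. The results concern real matrices with simple spectra. We do not treat the quaternionic problem of \cite{CZ}, or the conjectured positivity of the product formula at general coupling \cite{RV}.

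Section 2 introduces the Jacobian of the determinant map on triples of symmetric matrices and describes a degeneration of the curve into $n$ lines. In Section 3 we express this Jacobian through a theta constant, identify the theta characteristics of real pairs, and prove both theorems. Section 4 treats $n=3$, where $W$ is elementary. The asymptotics needed for the degeneration are computed in the Appendix.

\section{Symmetric determinantal representations}

{\bf 1. Theta characteristics.} We need the following classical facts \cite{F,M}. A theta characteristic of $\Sigma$ is a line bundle $\delta$ whose square is the canonical bundle. It is determined by the quadratic form
\begin{equation*}
q_\delta(\gamma)=h^0(\delta+\gamma/2)+h^0(\delta)\bmod2,\qquad\gamma\in H_1(\Sigma,\Z/2),
\end{equation*}
whose polarization is the intersection form. A symplectic basis labels the theta characteristics by pairs $[\mu,\nu]$, $\mu,\nu\in\{0,1\}^g$, in such a way that $q_\delta(\alpha_j)=\mu_j$. The theta constant
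\begin{equation*}
\theta[\mu,\nu](\tau)=\sum_{m\in\Z^g+\mu/2}\exp\big(\pi\imath\,m^T\tau m+\pi\imath\,m^T\nu\big)
\end{equation*}
is nonzero exactly when $h^0(\delta)=0$. By the transformation law of theta constants, the number
\begin{equation}\label{d1}
T(f,\delta)=\theta[\mu,\nu](\tau)^8\,(\det\Omega)^{-4}
\end{equation}
does not depend on the symplectic basis. Siegel modular forms are algebraic sections of powers of the Hodge bundle \cite[Ch.~V]{FC}, and the differentials \rf{i5} trivialize this bundle. Hence $T$ is a regular function on the base of any algebraic family of pairs $(f,\delta)$ with $D(f)\neq0$.

Let $\cS$ be the space of triples $M=(M_0,M_1,M_2)$ of complex symmetric $n\times n$ matrices, and $V$ the space of ternary forms of degree $n$. Write $M(x)=\sum x_iM_i$, $F=\det M(x)$, and let $\cS^\circ\subset\cS$ be the set where $D\ne0$. We use the theorem of A.~C.~Dixon \cite{D} in the form given in \cite[Section 4]{B}. For $M\in\cS^\circ$ there is an exact sequence
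\begin{equation}\label{d2}
0\to\cO_{\PP^2}(-1)^n\xrightarrow{\ M(x)\ }\cO_{\PP^2}^n\to\cF\to0,
\end{equation}
where $\cF$ is a line bundle on $\Sigma$ and $H^0(\cF)=\C^n$. The adjugate matrix $\adj M(x)$ defines an isomorphism $\cF^2\simeq\cO_\Sigma(n-1)$, which takes the products of basic sections to its entries. The bundle $\delta_M=\cF(-1)$ is a theta characteristic with $h^0=h^1=0$. Two triples $M,M'$ with the same determinant have the same theta characteristic if and only if $M'=PMP^T$ for some $P\in GL(n,\C)$.

In particular, $T(M)=T(f,\delta_M)$ is a regular function on $\cS^\circ$ without zeros.

\medskip\noindent
{\bf 2. The Jacobian.} For $M\in\cS$ consider the complex
\begin{equation}\label{d3}
0\to\mathfrak{sl}_n\xrightarrow{\ \iota\ }\cS\xrightarrow{\ d\ }V\to0,
\end{equation}
where $\iota(X)=XM+MX^T$, and $d(Y)=\tr\big(Y(x)\adj M(x)\big)$ is the differential of the determinant.

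\begin{lemma}\label{l1}
The complex \rf{d3} is exact for $M\in\cS^\circ$.
\end{lemma}
{\it Proof.} If $\iota(X)=0$, then $X$ preserves the image of $M(x)$ and induces an endomorphism of the line bundle $\cF$. So $X$ acts on $H^0(\cF)=\C^n$ by a scalar, and $X=0$.

The kernel $\mathcal E$ of $\cO_\Sigma^n\to\cF$ is a quotient of $\cO_\Sigma(-1)^n$. Then $\mathcal E\otimes\cF$ is a quotient of $\delta_M^{\oplus n}$, and $H^1(\mathcal E\otimes\cF)=0$. Therefore $H^0(\cF)\otimes H^0(\cF)\to H^0(\cF^2)$ is onto. This means that the entries of $\adj M(x)$ span all forms of degree $n-1$, so $d$ is onto. Finally, $\dim\cS=\dim\mathfrak{sl}_n+\dim V$. \hfill$\Box$

\smallskip
Fix volume forms on the three spaces. Take a basis $X_p$ of $\mathfrak{sl}_n$ of unit volume and complete the vectors $\iota X_p$ by vectors $Y_q$ to a basis of $\cS$. The determinant of the complex,
\begin{equation}\label{d4}
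R(M)=\frac{\operatorname{vol}_V(dY_q)}{\operatorname{vol}_{\cS}(\iota X_p,Y_q)},
\end{equation}
does not depend on these bases. It is a regular function on $\cS^\circ$ without zeros.

For $M=(1,A,B)$ the complex \rf{d3} contains the subcomplex
\begin{equation}\label{d5}
0\to\mathfrak{so}_n\to\{Y\in\cS:\ Y_0=0\}\to\{f\in V:\ f_{00}=0\}\to0 .
\end{equation}
The quotient is exact and does not depend on $A,B$. Thus we may, and do, normalize $R$ so that $R(1,A,B)$ is the determinant of \rf{d5} for the following volume forms: those given by the basis $E_{ij}-E_{ji}$ $(i<j)$, by the coordinates $A_{ij},B_{ij}$ $(i\le j)$, and by the coordinates $f_{ij}$. The first of them defines an invariant measure on $O(n)$, of total mass
\begin{equation}\label{d6}
\prod_{m=1}^n\operatorname{vol}S^{m-1}=2^n\kappa_n .
\end{equation}
Let $\Phi:O(n)\to\R^N$ send $k$ to the mixed coefficients of \rf{i3}, with $A,B$ as in \rf{i1}.

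\begin{lemma}\label{l2}
At the points where $D(f)\ne0$, the Jacobian of $\Phi$ equals $\pm R(1,A,B)$.
\end{lemma}
{\it Proof.} Compute the determinant of \rf{d5}, taking for $Y_q$ the variations of $a$, $b$ and $k$. The $A$-components of the vectors $\iota X_p$ and $\partial/\partial a_i$ have determinant $\pm\Delta(a)$. The variations of $b$ and $k$ do not change $A$, and their $B$-components have determinant $\pm\Delta(b)$. So the denominator is $\pm\Delta(a)\Delta(b)$. Since $f_{i0}=e_i(a)$ and $f_{0j}=e_j(b)$, the numerator is $\pm\Delta(a)\Delta(b)$ times the Jacobian of $\Phi$. \hfill$\Box$

\medskip\noindent
{\bf 3. Degeneration into lines.} Fix distinct positive numbers $s_1,\ldots,s_n$ and put
\begin{equation*}
\ell_i=1+s_ix+s_i^2y,\qquad L=\prod_i\ell_i,\qquad L_{ij}=\frac L{\ell_i\ell_j}.
\end{equation*}
No three of the lines $\ell_i=0$ are concurrent. They meet at $N$ real points $p_{ij}$ of the affine plane, none of which lies on $y=0$. Evaluation at these points shows that the $L_{ij}$ form a basis of the polynomials of degree at most $n-2$. Consider the family
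\begin{equation}\label{d7}
f_{\ve,u}=L-\ve^2y^2\sum_{i<j}u_{ij}L_{ij},\qquad\ve>0,\quad u_{ij}\in\C,\quad|u_{ij}|=1,
\end{equation}
and write $f_\ve$ for its member with all $u_{ij}=1$.

The critical value of $f_{\ve,u}$ near $p_{ij}$ is $\ve^2u_{ij}$ times a nonzero constant, up to $O(\ve^4)$. Hence for small $\ve$ the curves are smooth. Let $\gamma_{ij}$ be the cycle vanishing at $p_{ij}$. When one parameter $u_{ij}$ runs around its circle, the monodromy is the Picard--Lefschetz transformation in $\gamma_{ij}$.

The cycles $\gamma_{ij}$ with $i<j<n$ are $g$ disjoint loops with connected complement, so they are the $\alpha$-cycles of a symplectic basis. Near $p_{ij}$ the curve $f_\ve=0$ has the form $zw=\mathrm{const}$ in real local coordinates, and conjugation reverses the circle $|z|=\mathrm{const}$. Thus for $f_\ve$ these cycles span the anti-invariant lattice. We always use such a basis for $f_\ve$.

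Now look for representations of \rf{d7} of the form
\begin{equation}\label{d8}
A=\diag(s_i),\qquad B=\diag(s_i^2)+\ve C,
\end{equation}
where $C$ is symmetric with zero diagonal. Expanding the determinant, we get
\begin{equation}\label{d9}
\det(1+xA+yB)=L-\ve^2y^2\sum_{i<j}\big(C_{ij}^2+\ve r_{ij}(\ve,C)\big)L_{ij}
\end{equation}
with real polynomials $r_{ij}$. By the implicit function theorem, for small $\ve$ there are $2^N$ solutions
\begin{equation}\label{d10}
C_{ij}=\pm\sqrt{u_{ij}}+O(\ve).
\end{equation}
They form a covering of the torus of parameters $u$, and are real for $f_\ve$. Let $M_\ve=(1,A,B)$ be any one of the solutions for $f_\ve$.

\begin{lemma}\label{l3}
As $\ve\to0$, we have $\theta[0,\nu](\tau)\to1$ for all $\nu$, and
\begin{equation}\label{d11}
\begin{split}
|D(f_\ve)|&\sim\ve^{2N}\Delta(s)^{6n-10},\qquad|\det\Omega|\to\Delta(s)^{2-n},\\
|R(M_\ve)|&\sim(2\ve)^N\Delta(s)^{n-1}.
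\end{split}
\end{equation}
\end{lemma}
The proof is postponed to the Appendix.

\section{The density}

{\bf 1. Two propositions.} A real symmetric pair $(A,B)$ with $D(f)\neq0$ has $f\in\cH$, since a multiple eigenvalue of $xA+yB$ gives a singular point of the curve. Its stabilizer in $O(n)$ is $\{\pm1\}$, since a common invariant subspace would make $F$ reducible.

\begin{proposition}\label{p1}
For $f\in\cH$, the real symmetric pairs with $\det(1+xA+yB)=f$ form exactly $2^g$ orbits of $O(n)$. In an adapted basis their theta characteristics are $[0,\nu]$, $\nu\in\{0,1\}^g$, each occurring once.
\end{proposition}
The existence of these orbits, their number, and a description by half-periods are known \cite{V,HV}. We include a proof because we need the labelling in terms of $\Lambda^-$. The covering argument in it follows \cite{LP}.

\begin{proposition}\label{p2}
On $\cS^\circ$ we have
\begin{equation}\label{m1}
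R(M)^2\,T(M)=\pm4^N D(f),
\end{equation}
where the sign depends only on $n$.
\end{proposition}
For $n=4$, the factorization of the discriminant of a symmetric determinant into a square and another invariant goes back to G.~Salmon, see \cite{G,PSV}. Comparing a theta constant with invariants by means of invertible functions is the method used for Klein's formula in \cite{LRZ}.

\medskip\noindent
{\it Proof of Proposition \ref{p1}.} We begin with $f=f_\ve$. It lies in $\cH$, being smooth and represented by a real pair. Let $(A,B)$ be any real representation. After a conjugation, $A=\diag(s_i)$. The terms of $f_\ve$ linear in $y$ give $B_{ii}=s_i^2$, and the coefficient of $y^2$ gives $\sum_{i<j}B_{ij}^2=N\ve^2$. So the pair has the form \rf{d8} with bounded $C$, and by \rf{d9} it is one of the solutions \rf{d10}.

If two solutions are related by $M'=PMP^T$, then $P$ is orthogonal and commutes with $A$, so $P$ is a diagonal matrix of signs. We get $2^{N-(n-1)}=2^g$ orbits, with distinct theta characteristics.

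Let $\delta$ be one of them, and move $u_{ij}$ once around its circle. In \rf{d10} this changes the sign of $C_{ij}$ and no other sign. Conjugation by a matrix of signs cannot do this, because it preserves the products $C_{ij}C_{jl}C_{li}$. Therefore the Picard--Lefschetz transformation in $\gamma=\gamma_{ij}$ does not fix $\delta$. On the other hand,
\begin{equation*}
q_\delta\big(\eta+(\eta\cdot\gamma)\gamma\big)=q_\delta(\eta)+(\eta\cdot\gamma)\big(q_\delta(\gamma)+1\big).
\end{equation*}
Thus $q_\delta(\gamma_{ij})=0$ for all $i<j$, that is, $\delta$ is of the form $[0,\nu]$. There are just $2^g$ such characteristics, which proves the statement for $f_\ve$.

Next, $\cH$ is connected. Indeed, strictly hyperbolic polynomials form a connected open subset of the real affine space $f_{00}=1$ by the theorem of W.~Nuij \cite{N}, and their curves have no real singular points. For $n\ge3$, singularities at two given distinct points impose six independent linear conditions. A pair of conjugate points depends on four real parameters. So the polynomials with $D=0$ form a semialgebraic subset of codimension at least two in Nuij's set, and do not disconnect it.

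The map from real pairs with $D\ne0$ to $\cH$ is a submersion, by the exactness of \rf{d5}. It is proper, since $\tr A^2$ and $\tr B^2$ are polynomials in the coefficients of $f$. Its fibers have dimension $N$, and $O(n)/\{\pm1\}$ acts freely on them. Hence the orbits form a finite covering of $\cH$. Along a path in $\cH$, the theta characteristics of the sheets and the lattice $\Lambda^-$ are carried by parallel transport. The statement therefore extends from $f_\ve$ to all of $\cH$. \hfill$\Box$

\medskip\noindent
{\it Proof of Proposition \ref{p2}.} The function $\Xi=R^2T/D$ is regular and has no zeros on $\cS^\circ$. Under the scaling of $M$, the maps $d$ and $\iota$ have degrees $n-1$ and $1$, and the differentials \rf{i5} have degree $-n$. This gives
\begin{equation*}
\deg R=\frac{n(n^2-1)}2,\qquad\deg T=4gn,\qquad\deg D=3n(n-1)^2,
\end{equation*}
so that $\Xi$ is homogeneous of degree zero.

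Consider the following subsets of $\cS$:
\begin{align*}
Z_1&=\{M:\ M(x)v=0,\ v^TM_iv=0\ (i=0,1,2)\ \text{ for some }x\ne0,\ v\ne0\},\\
Z_2&=\{M:\ \dim\ker M(x)\ge2\ \text{ for some }x\ne0\}.
\end{align*}
They are closed irreducible cones, being the images of homogeneous vector subbundles of the trivial bundles with fiber $\cS$ over $\PP^2\times\PP^{n-1}$ and $\PP^2\times Gr(2,n)$. If $\dim\ker M(x)\ge2$, then $\adj M(x)=0$ and $x$ is a singular point of $F$. If $\ker M(x)$ is spanned by $v$, then $\adj M(x)$ is a nonzero multiple of $vv^T$, and $\partial_iF(x)$ is the same multiple of $v^TM_iv$. Therefore
\begin{equation*}
\cS\setminus\cS^\circ=Z_1\cup Z_2 .
\end{equation*}

The diagonal triple $M^*=\lim_{\ve\to0}M_\ve$ belongs to $Z_2$. It does not belong to $Z_1$. Indeed, a vector $v\in\ker M^*(x)$ has at most two nonzero coordinates $v_i,v_j$, and $v_i^2\ell_i+v_j^2\ell_j=0$ forces $v=0$. In particular, $Z_2$ is an irreducible component of the hypersurface $D=0$; let $P_2$ be its equation. Let $P_1$ be the equation of $Z_1$ if this set is a component too; otherwise omit $P_1$ from what follows. An invertible regular function on $\cS^\circ$ has the form
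\begin{equation*}
\Xi=\mathrm{const}\cdot P_1^{m_1}P_2^{m_2},\qquad m_1,m_2\in\Z .
\end{equation*}
By Proposition \ref{p1}, the characteristic of $M_\ve$ is of the form $[0,\nu]$. So Lemma \ref{l3} gives
\begin{equation}\label{m2}
|\Xi(M_\ve)|\to4^N\Delta(s)^{(2n-2)+(4n-8)-(6n-10)}=4^N .
\end{equation}
Since $P_1(M^*)\ne0$ and $P_2(M^*)=0$, we get $m_2=0$. Then $m_1=0$, because $\deg\Xi=0$. Thus $\Xi$ is a constant of modulus $4^N$.

Finally, the periods of real differentials over anti-invariant cycles are imaginary, so $\Omega$ is real in an adapted basis. The numbers $R(M_\ve)$ and $D(f_\ve)$ are real as well, and the theta constant tends to $1$. Hence the constant is real. \hfill$\Box$

\medskip\noindent
{\bf 2. Proof of Theorem \ref{t1}.} First we check that $D(f)\neq0$ for almost all $k\in O(n)$. Choose $k$ so that $B$ is a tridiagonal matrix with nonzero off-diagonal entries; such a matrix exists for every simple spectrum $b$. Then $xA+yB$ has simple spectrum for all real $(x,y)\neq0$, and $f$ is strictly hyperbolic.

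Consider the curves $F+x_1x_2H=0$, where $H$ is a form of degree $n-2$. Their base points are the simple zeros of $F$ on the lines $x_1=0$ and $x_2=0$, and all these curves are smooth there. By Bertini's theorem a generic one is smooth, so it lies in $\cH$ for a generic small real $H$. By Proposition \ref{p1} it is represented by a real pair, whose spectra are again $a$ and $b$. Thus the analytic function $D$ does not vanish identically on $O(n)$. It does not vanish identically on either component, since changing the sign of a column of $k$ does not change $B$.

Now let $f\in\cH$ have $f_{i0}=e_i(a)$ and $f_{0j}=e_j(b)$. Each orbit of Proposition \ref{p1} corresponds to one double coset in $O(n)$ of the group of diagonal matrices of signs. The stabilizer of the pair is $\{\pm1\}$, so this double coset has $2^{2n-1}$ elements. By Lemma \ref{l2}, \rf{d6} and \rf{m1}, the density at $f$ equals
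\begin{equation}\label{m3}
\frac{2^{2n-1}}{2^n\kappa_n}\sum_{\text{orbits}}\frac1{|R|}
=\frac1{\kappa_n(\det\Omega)^2|D(f)|^{1/2}}\cdot\frac1{2^g}\sum_{\nu}\big|\theta[0,\nu](\tau)\big|^4 .
\end{equation}
Here we used $N=g+n-1$. Outside $\cH$ the density is zero.

It remains to remove the absolute values. Join $f$ to $f_\ve$ by a path in $\cH$, continue this path by letting $\ve\to0$, and transport an adapted basis along it. By \rf{m1}, each $\theta[0,\nu]^8$ is real and nonzero on the path. So the argument of $\theta[0,\nu]$ is constant, and it is zero by Lemma \ref{l3}. Now
\begin{equation*}
\frac1{2^g}\sum_\nu\theta[0,\nu]^4=\sum_{m_1,\ldots,m_4\in\Z^g}e^{\pi\imath\sum_rm_r^T\tau m_r}\cdot\frac1{2^g}\sum_\nu(-1)^{\nu^T(m_1+\ldots+m_4)} .
\end{equation*}
The last factor selects the integral $4\times g$ matrices with rows $m_r$ whose columns lie in $D_4$. The sum is $\Theta_{D_4}(\tau)$, and \rf{m3} turns into \rf{i7}. This also shows that $W>0$ on $\cH$. \hfill$\Box$

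\medskip\noindent
{\bf 3. Proof of Theorem \ref{t2}.} For the spectrum $c$ of $A+B$ we have
\begin{equation*}
e_m(c)=\sum_{i+j=m}f_{ij},\qquad m=1,\ldots,n .
\end{equation*}
Replacing the coordinates $f_{1,m-1}$ by $e_m(c)$, $m=2,\ldots,n$, preserves Lebesgue measure. On a hyperplane $e_1(c)=\mathrm{const}$ we have $de_2\cdots de_n=\Delta(c)\,dc_1\cdots dc_{n-1}$. So \rf{i8} follows from \rf{i7}.

For (ii), apply Theorem \ref{t1} to the pair $(A^{-1},B)$. Then $F(0,x,y)=\det(x+yAB)/e_n(a)$, so the spectrum $c$ of $AB$ satisfies
\begin{equation*}
f_{n-j,j}=\frac{e_j(c)}{e_n(a)},\qquad j=1,\ldots,n-1 .
\end{equation*}
On a hypersurface $e_n(c)=\mathrm{const}$ we have $de_1\cdots de_{n-1}=\Delta(c)\prod_{i<n}dc_i/c_i$. Substituting the resulting law of $c$ into \rf{i2}, we obtain \rf{i9}. \hfill$\Box$

\begin{remark}
Theorem \ref{t1} contains the evaluation
\begin{equation*}
\int_{\R^N}W(f)\prod_{i,j\ge1}df_{ij}=\prod_{m=1}^n\frac{\pi^{m/2}}{\Gamma(m/2)}
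\end{equation*}
of an integral over hyperbolic curves with prescribed intersections with two lines. Its value does not depend on the intersection points.
\end{remark}

\section{Example: matrices of order three}

For $n=3$ the curve is a cubic with two real components. Its period lattice is rectangular, so we may take $\tau$ imaginary. Let $I_4,I_6$ be the classical invariants of the ternary cubic $F$, of degrees $4$ and $6$ in its coefficients. We normalize them so that the curve with the differential $dx/\partial_yf$ is isomorphic to
\begin{equation*}
Y^2=4X^3-\frac{I_4}{12}X-\frac{I_6}{216}
\end{equation*}
with the differential $dX/Y$. Then $1728\,|D(f)|=I_4^3-I_6^2$.

The value of the Weierstrass function at the imaginary half-period $\pi\imath\,\Omega$ is the smallest root of the right hand side. By Jacobi's formula it equals
\begin{equation*}
-\frac{\theta[0,0]^4+\theta[0,1]^4}{12\,\Omega^2}=-\frac{\Theta_{D_4}(\tau)}{6\,\Omega^2}.
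\end{equation*}
Thus $\vartheta=\Theta_{D_4}(\tau)/\Omega^2$ is the largest root of the equation $4\vartheta^3-3I_4\vartheta+I_6=0$, and on $\cH$
\begin{equation}\label{e1}
W(f)=\sqrt{\frac{1728\,I_4}{I_4^3-I_6^2}}\ \cos\Big(\frac13\arccos\frac{-I_6}{I_4^{3/2}}\Big).
\end{equation}
Up to the explicit factors in Theorem \ref{t2}, the Horn density is the integral of \rf{e1} along a pencil $F+t\,x_1x_2(x_1-x_2)$, and the kernel of the product formula is its integral along a pencil $F+t\,x_0x_1x_2$.

\appendix
\section{Proof of Lemma \ref{l3}}

Write $\Delta=\Delta(s)$ and $\sigma=s_1\cdots s_n$. The substitution $x=\xi+\zeta$, $y=\xi\zeta$ gives
\begin{equation}\label{a1}
\ell_i=(1+s_i\xi)(1+s_i\zeta),\qquad L=Q(\xi)Q(\zeta),\qquad Q(\xi)=\prod_i(1+s_i\xi).
\end{equation}
Below, determinants of families of polynomials are taken in monomial bases. The polynomials $Q_i=Q/(1+s_i\xi)$ have determinant $\pm\Delta$, and
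\begin{equation*}
Q_i(\xi)Q_j(\zeta)-Q_j(\xi)Q_i(\zeta)=(s_j-s_i)(\xi-\zeta)L_{ij}.
\end{equation*}
Multiplication by $\xi-\zeta$ identifies, over $\Z$, the polynomials in $x,y$ of degree at most $n-2$ with the exterior square of the space of polynomials in $\xi$ of degree at most $n-1$. The vectors $Q_i\wedge Q_j$ have determinant $\pm\Delta^{n-1}$. Hence
\begin{equation}\label{a2}
\det(L_{ij})=\pm\Delta^{n-2}.
\end{equation}

{\it The Jacobian.} In the determinant of \rf{d5} take for $Y_q$ the variations of $A_{ii}$, $B_{ii}$ and $B_{ij}$. The denominator is $\pm\Delta$. The corresponding derivatives of $f$ are
\begin{equation*}
\frac{xL}{\ell_i}+O(\ve),\qquad\frac{yL}{\ell_i}+O(\ve),\qquad-2\ve\big(C_{ij}y^2L_{ij}+O(\ve)\big).
\end{equation*}
Order the monomials by the power of $y$. The leading terms then form a block triangular matrix, whose diagonal blocks have determinants $\pm\Delta$, $\pm\Delta$ and, asymptotically, $\pm(2\ve)^N\Delta^{n-2}$. This gives the formula for $R$.

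\smallskip
{\it The periods.} Put $\Delta'=\Delta(s_1,\ldots,s_{n-1})$. By \rf{a2} with $n-1$ in place of $n$, the polynomials $L_{ij}/\ell_n$, $i<j<n$, have determinant $\pm\Delta'^{\,n-3}$. Use them as numerators in \rf{i5}. The period of such a differential over $\gamma_{lm}$, $l<m<n$, divided by $2\pi\imath$, tends up to sign to the double residue of
\begin{equation*}
\frac{dx\wedge dy}{\ell_i\ell_j\ell_n}
\end{equation*}
at $p_{lm}$. This residue vanishes for $(l,m)\ne(i,j)$. At $p_{ij}$ it equals
\begin{equation*}
\pm\big((s_i-s_j)(s_i-s_n)(s_j-s_n)\big)^{-1}.
\end{equation*}
Therefore $\Delta'^{\,n-3}|\det\Omega|\to\Delta'^{\,-1}(\Delta/\Delta')^{2-n}$, that is, $|\det\Omega|\to\Delta^{2-n}$.

\smallskip
{\it The theta constants.} For $m\in\R^g$ let $\omega$ be the holomorphic differential with $\alpha$-periods $m_j$. The cycles $\alpha_j$ are the cores of disjoint annuli, whose moduli $\rho_j$ tend to infinity. By the Riemann bilinear relations and the Cauchy--Schwarz inequality on each annulus,
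\begin{equation*}
m^T(\operatorname{Im}\tau)\,m=\frac\imath2\int_\Sigma\omega\wedge\bar\omega\ \ge\ \sum_j\rho_jm_j^2 .
\end{equation*}
So only the term $m=0$ of the series $\theta[0,\nu]$ survives in the limit.

\smallskip
{\it The discriminant.} Let $\bar f=F(0,x,y)$. Its discriminant satisfies $\Res(\partial_x\bar f,\partial_y\bar f)=\pm n^{n-2}\operatorname{disc}\bar f$. At an affine critical point of $f$, Euler's identity gives $\partial_0F=nf$. If $\operatorname{disc}\bar f\neq0$, the Poisson formula for the resultant \cite[Ch.~13]{GKZ} turns \rf{i4} into
\begin{equation}\label{a3}
D(f)=\pm n^{n(n-2)}(\operatorname{disc}\bar f)^{n-1}\prod_{df(p)=0}f(p).
\end{equation}
For $f=L$ we have $|\operatorname{disc}\bar L|=\sigma^{2(n-1)}\Delta^2$. By \rf{a1}, every unordered pair $\{\xi,\zeta\}$ of distinct roots of $Q$, or of distinct roots of $Q'$, gives a critical point of $L$. These are $N+g=(n-1)^2$ points, so by B\'ezout's theorem there are no others and all of them are nondegenerate.

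The product of the values of $L$ at the points of the second kind is
\begin{equation*}
\Big(\prod_{Q'(r)=0}Q(r)\Big)^{n-2}=\pm\Big(\frac{\Delta^2}{n^n\sigma^{n-1}}\Big)^{n-2}.
\end{equation*}
The points of the first kind are the nodes $p_{ij}$, where $y=(s_is_j)^{-1}$ and $\ell_l=(1-s_l/s_i)(1-s_l/s_j)$. The product of the critical values of $f_\ve$ near them is asymptotic to
\begin{equation*}
\prod_{i<j}\big(-\ve^2y^2L_{ij}\big)(p_{ij})=\pm\ve^{2N}\sigma^{-n(n-1)}\Delta^{2(n-2)} .
\end{equation*}
Substitute these three factors into \rf{a3}. The powers of $n$ and $\sigma$ cancel, and we get $|D(f_\ve)|\sim\ve^{2N}\Delta^{6n-10}$. \hfill$\Box$

\end{document}
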